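\documentclass[letterpaper,11pt]{amsart}
\usepackage{fullpage,amsmath,amssymb,amsthm}
\usepackage[hidelinks]{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{fact}[theorem]{Fact}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newcommand{\E}{\mathbb E}
\newcommand{\e}{\mathrm e}
\newcommand{\eps}{\varepsilon}
\newcommand{\Cov}{\operatorname{Cov}}
\newcommand{\osc}{\operatorname{osc}}
\newcommand{\nmax}[1]{\|#1\|_{\max}}
\newcommand{\navg}[1]{\|#1\|_{\mathrm{avg}}}

\title{Zero-freeness and Deterministic Approximate Counting of Colorings below $2\Delta$ on Graphs of Unbounded Degree}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We give a deterministic fully polynomial-time approximation scheme (\textbf{FPTAS}) for counting the proper $q$-colorings of any graph of maximum degree $\Delta$ when $q\ge(11/6+\delta)\Delta$. The exponent of the running time depends only on $\delta$, so $\Delta$ may be linear in the number of vertices. Up to the slack $\delta$, this derandomizes Vigoda's approximation scheme on all graphs. The best previous deterministic result without a degree bound, due to Yin and Zhang (2026), requires $q\ge(2+\delta)\Delta$.

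More generally, we show that coupling independence implies such an \textbf{FPTAS} whenever $q\ge(\e/(\e-1)+\delta)\Delta$. For triangle-free graphs of large degree this gives the constant $1.763\ldots$. The main step is a zero-free region whose width does not depend on $\Delta$. We obtain it by keeping complex marginal vectors in a convex enclosure of a polytope, which the recursion preserves without loss.
\end{abstract}

\maketitle

\section{Introduction}

A proper $q$-coloring of a graph $G=(V,E)$ is a map $\tau:V\to[q]$ that gives different colors to the two ends of every edge. We write $\Omega(G,q)$ for the set of these maps, $n$ for $|V|$, and $\Delta\ge3$ for the maximum degree. Approximating $|\Omega(G,q)|$ is a standard test for counting algorithms, and progress is measured by the ratio $q/\Delta$.

Randomized algorithms for this problem do not need $\Delta$ to be bounded. Jerrum \cite{Jer95} gave a polynomial-time scheme for $q>2\Delta$, and Vigoda \cite{Vig00} reached $q>11\Delta/6$ with the flip dynamics. Refinements of his coupling give $11/6-\eps_0$ for a small $\eps_0>0$ \cite{CDMPP19}, and $1.809$ for $\Delta\ge125$ \cite{CV25}.

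Deterministic algorithms have caught up when $\Delta$ is a constant. After the correlation-decay algorithms of \cite{GK12,LY13}, zero-freeness gave an \textbf{FPTAS} for $q\ge2\Delta$ \cite{LSS19} and then slightly below $2\Delta$ \cite{BBR26}. Chen, Feng, Guo, Zhang and Zou \cite{CFGZZ25} derived an \textbf{FPTAS} from coupling independence and matched the randomized ranges above. Shao and Shi \cite{SS26} deduced zero-freeness from the same property. However, the exponents of the algorithms in \cite{LSS19,BBR26,CFGZZ25} grow with $\Delta$, and for $\Delta=\Theta(n)$ their bounds are no better than exact counting.

Yin and Zhang \cite{YZ26} recently removed the dependence on $\Delta$ for $q\ge(2+\delta)\Delta$. They solve the problem at very high temperature and extrapolate through a zero-free region of uniform width. Their range is that of Dobrushin's condition. Below $2\Delta$ this condition fails, and to our knowledge no deterministic subexponential-time scheme was known for general graphs.

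In this work, we pass the $2\Delta$ barrier in fixed polynomial time. Our approach resembles that of Li and Yang \cite{LY26}. They view each step of a marginal recursion as a linear-fractional map, and they enclose the whole marginal vector in a polytope instead of bounding its coordinates separately. The joint constraints let their algorithm contract as well as the true marginals do. We use convex enclosures for \emph{complex} marginal vectors. As a result, the only correlation decay we need is a bound on the true, real Gibbs distributions.

\subsection{Main results}

\subsubsection*{Computation model}
An $\eps$-approximation to $Z>0$ is a number in $[(1-\eps)Z,(1+\eps)Z]$. As in \cite{YZ26}, running time counts arithmetic operations and comparisons. Apart from calls to the algorithm of \cite{YZ26}, we work only with rational numbers of polynomial length.

\begin{theorem}[Colorings]\label{thm:main}
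Fix $\delta>0$. There is a deterministic algorithm that, given a graph $G$, an integer $q\ge(11/6+\delta)\Delta$ and $\eps\in(0,1)$, outputs an $\eps$-approximation to $|\Omega(G,q)|$ in time $(n/\eps)^{O_\delta(1)}$.
\end{theorem}

This follows from a general statement. Roughly, a graph is $C$-coupling independent if, under any boundary condition, coloring one more boundary vertex changes a random coloring in at most $C$ places on average. Definition~\ref{def:ci} makes this precise.

\begin{theorem}[Counting from coupling independence]\label{thm:general}
Fix $\delta,C>0$. There is a deterministic algorithm that, given a graph $G$ that is $C$-coupling independent for $q\ge\bigl(\frac{\e}{\e-1}+\delta\bigr)\Delta$ colors and $\eps\in(0,1)$, outputs an $\eps$-approximation to $|\Omega(G,q)|$ in time $(n/\eps)^{O_{\delta,C}(1)}$.
\end{theorem}

Here $\e/(\e-1)=1.581\ldots$. Let $\alpha^*=1.763\ldots$ be the solution of $\alpha=\e^{1/\alpha}$.

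\begin{corollary}[Triangle-free graphs]\label{cor:trianglefree}
For every $\delta>0$ there is $\Delta_1$ such that the conclusion of Theorem~\ref{thm:main} holds for triangle-free graphs with $\Delta\ge\Delta_1$ and $q\ge(\alpha^*+\delta)\Delta$.
\end{corollary}

\subsection{Technical overview}

\subsubsection*{Switching on one class at a time}
We divide $V$ into a constant number $K$ of classes, so that every vertex has about $\Delta/K$ neighbors in each class. Starting from the empty graph, we switch the classes on one after another. We prove that the partition function has no zeros within a constant distance of this path. Interpolation then reduces the count to the high-temperature algorithm of \cite{YZ26}.

\subsubsection*{Enclosures for complex marginals}
A marginal ratio is a linear-fractional function of the weight vector of any single vertex $v$. Suppose that the marginal vector of $v$ is close to a suitable real polytope. We then write the weight vector of $v$ as a sum of vectors, each concentrated on one color, so that the resulting partition functions have \emph{exactly} the same argument. Every marginal vector of the original instance is then a convex combination of marginal vectors of the pieces. Thus a convex enclosure survives the elimination of an entire class, however many vertices it has.

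It remains to check the enclosure once the whole class has been split. There, induction on the classes gives analyticity, Cauchy's estimate leaves only a first derivative at a real point, and coupling independence bounds this derivative. The radius shrinks once per class, hence only $K$ times.

\subsubsection*{Hard constraints}
Two difficulties come from the hard constraints. First, a vertex that leaves its color can have a large effect on a few colors at other vertices. The enclosure therefore has two constraints, on the largest and on the average error, and Section~\ref{sec:influence} shows that the average contracts. Second, the vacated color can be taken by a neighbor, whose own color can be taken in turn. These cascades are summable when $\ln\frac{q}{q-\Delta}<1$, which is the source of the constant $\e/(\e-1)$.

\subsection{Discussion}

\subsubsection*{The constant $11/6$}
For fixed $\Delta\ge125$, the range $q\ge1.809\Delta$ of \cite{CV25,CFGZZ25} is larger than ours. Theorem~\ref{thm:general} transfers any degree-independent bound on coupling independence above $1.582\Delta$ to graphs of unbounded degree. We have not rederived such a bound from the couplings of \cite{CDMPP19,CV25}, and we do not claim their constants.

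\subsubsection*{The exponent}
Our exponent is a very large function of $\delta$ and $C$, and we have not tried to optimize it. We do not know whether it can be made an absolute constant, or whether $\e/(\e-1)$ can be replaced by $1$ in Theorem~\ref{thm:general}.

\subsection{Organization}
Section~\ref{sec:prelim} collects notation and quoted results. Section~\ref{sec:influence} proves two lemmas on real Gibbs distributions. Section~\ref{sec:zero} establishes zero-freeness, and Section~\ref{sec:fptas} derives Theorem~\ref{thm:general}. Section~\ref{sec:ci} verifies coupling independence for Theorem~\ref{thm:main} and Corollary~\ref{cor:trianglefree}. The base case of the induction in Section~\ref{sec:zero} is proved in Appendix~\ref{app:base}.

\subsection{AI disclosure}
This paper, including its proofs, was produced by an AI system. It has not been independently verified.

\section{Preliminaries}\label{sec:prelim}

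\subsection{Mathematical notations}
Put $s=q-\Delta$ and $Q=[q]\cup\{\star\}$, where $\star$ means that a vertex is uncolored. An assignment with values in $Q$ is \emph{proper} if no edge has the same color from $[q]$ at both ends. We write $u\sim v$ for adjacency, and $\tau^{v\gets b}$ for $\tau$ with its entry at $v$ replaced by $b$.

Let $U\subseteq V$ and $\sigma\in Q^{V\setminus U}$, where $\sigma$ need not be proper. Consider the colorings $\tau\in[q]^U$ that create no monochromatic edge with an end in $U$. We denote their number by $N_U(\sigma)$ and the uniform distribution on them by $\mu_U^\sigma$. Given the other vertices, the color of a vertex is uniform on a set of size at least $s$.

For a function $\varphi$ on $Q^U$, define
\[
\nmax{\varphi}=\max_{\tau,y,b}\bigl|\varphi(\tau^{y\gets b})-\varphi(\tau^{y\gets\star})\bigr|,
\qquad
\navg{\varphi}=\max_{\tau,y}\frac1q\sum_{b\in[q]}\bigl|\varphi(\tau^{y\gets b})-\varphi(\tau^{y\gets\star})\bigr|.
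\]

\subsection{Coupling independence}
The following is a form of the notion in \cite{CZ23,CF24,CFGZZ25}.

\begin{definition}\label{def:ci}
The graph $G$ is \emph{$C$-coupling independent} for $q$ colors if, for all $U$, $\sigma$, all $w\notin U$ with $\sigma_w=\star$ and all $c\in[q]$, the distributions $\mu_U^\sigma$ and $\mu_U^{\sigma^{w\gets c}}$ have a coupling with expected Hamming distance at most $C$.
\end{definition}

In Sections~\ref{sec:influence} and~\ref{sec:zero} we assume the hypotheses of Theorem~\ref{thm:general}, and that $\Delta$ is sufficiently large in terms of $\delta$ and $C$. In particular $q/s<\e$, $\Delta/s<\e-1$ and $s\ge8$.

For $w\notin U$ with $\sigma_w=\star$, let $f_{w,c}$ be the indicator that no neighbor of $w$ in $U$ has color $c$.

\begin{fact}\label{fact:basic}
Conditioning $\mu_U^\sigma$ on $f_{w,c}=1$ gives $\mu_U^{\sigma^{w\gets c}}$, and this event has probability at least $1/8$. For real $\varphi$, the conditioning changes $\E\varphi$ by at most $2C\nmax\varphi$. In particular $|\Cov(f_{w,c},\varphi)|\le2C\nmax\varphi$.
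\end{fact}

\begin{proof}
Exposing the neighbors of $w$ one by one gives $\E f_{w,c}\ge(1-1/s)^\Delta\ge\e^{-2}$. Recoloring one vertex changes $\varphi$ by at most $2\nmax\varphi$.
\end{proof}

\subsection{Balanced partitions}
Partitions of this kind were combined with coupling independence by Chen and Feng \cite{CF24} to study mixing times.

\begin{lemma}\label{lem:partition}
Fix $K\ge1$ and $\eta\in(0,1]$. For $\Delta$ large in terms of $K$ and $\eta$, one can find deterministically in polynomial time a partition $V_1,\ldots,V_K$ of $V$ in which every vertex has at most $(1+\eta)\Delta/K$ neighbors in each class.
\end{lemma}

\begin{proof}
We use the deterministic local lemma of \cite{CGH13}. It avoids a family of bad events in polynomial time if each shares variables with at most $d$ others, each has probability at most $(\e(d+1))^{-2}$, and their probabilities under partial assignments are computable in polynomial time. Choose the class of each vertex uniformly and independently, with one bad event for each vertex and class. Then $d\le K\Delta^2$, each event has probability at most $\exp(-\eta^2\Delta/(3K))$, and the conditional probabilities are binomial tails.
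\end{proof}

\subsection{Polymer models}
Take a finite set of polymers with complex weights $\zeta$ and a symmetric, reflexive incompatibility relation $\not\sim$. Let $\Xi$ be the sum of $\prod\zeta(\Gamma)$ over all pairwise compatible families.

\begin{theorem}[{\cite{KP86}; see also \cite[Chapter~5]{FV17}}]\label{thm:kp}
Suppose that a positive function $b$ satisfies $\sum_{\Gamma'\not\sim\Gamma}|\zeta(\Gamma')|\e^{b(\Gamma')}\le b(\Gamma)$ for all $\Gamma$. Then $\Xi\ne0$, and deleting a set $\mathcal D$ of polymers multiplies $|\Xi|$ by at most $\exp\bigl(\sum_{\Gamma\in\mathcal D}|\zeta(\Gamma)|\e^{b(\Gamma)}\bigr)$.
\end{theorem}

\subsection{Two counting algorithms}

\begin{theorem}[{\cite[Theorem~3]{YZ26}}]\label{thm:yz}
Let each vertex $v$ of a graph independently draw a spin $\tau_v$ from a given distribution on $k$ spins. Let the edge weights satisfy $0\le A_{uv}\le1$, and suppose that $\sum_{u\sim v}\E[1-A_{vu}(c,\tau_u)]\le1/100$ for every vertex $v$ and spin $c$. Then an $\eps$-approximation to $\E\prod_{uv\in E}A_{uv}(\tau_u,\tau_v)$ can be computed deterministically in time $\mathrm{poly}(n,k,1/\eps)$.
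\end{theorem}

The next statement is the case of colorings in \cite[Theorem~4]{CFGZZ25}. The other hypotheses of that theorem, permissiveness and a lower bound on marginals, hold for fixed $q\ge\Delta+2$.

\begin{theorem}[\cite{CFGZZ25}]\label{thm:cfgzz}
For fixed $\Delta$, $q\ge\Delta+2$ and $C$, there is an \textbf{FPTAS} for $|\Omega(G,q)|$ on $C$-coupling independent graphs of maximum degree at most $\Delta$.
\end{theorem}

\section{Influences in the Gibbs Distribution}\label{sec:influence}

\subsection{Functions that depend on few colors}
Fact~\ref{fact:basic} bounds a covariance by a constant. We need it to be small on average when $\varphi$ is sensitive to only a small fraction of the colors at each vertex.

\begin{lemma}\label{lem:thin}
There is a nondecreasing function $\omega$, depending only on $C$, with $\omega(\theta)\to0$ as $\theta\to0$ and the following property. For all $U,\sigma$, all $w\notin U$ with $\sigma_w=\star$, and every real $\varphi$ with $\nmax\varphi\le1$ and $\navg\varphi\le\theta$,
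\begin{equation}\label{eq:thin}
\frac1q\sum_{c\in[q]}\bigl|\Cov_{\mu_U^\sigma}(f_{w,c},\varphi)\bigr|\le\omega(\theta).
\end{equation}
\end{lemma}

\begin{proof}
Put $L=1+2C$ and $\vartheta=1/(8L)$. By Lemma~\ref{lem:partition}, there is a partition into $K_1=K_1(C)$ classes in which each vertex has at most $\vartheta s$ neighbors per class. Let $\omega_k(\theta)$ be the supremum of the left side of \eqref{eq:thin} over all instances in which $U$ meets at most $k$ classes. We show by induction that $\omega_k(\theta)\to0$, and take $\omega=\omega_{K_1}$.

\emph{One class.} Let $\mathcal L$ generate the dynamics on $[q]^U$ in which each vertex, at rate one, takes a uniform color not used by its neighbors. Given $F$, let $h$ solve $-\mathcal Lh=F-\E F$. Write $\osc_y$ for the largest change of a function under recoloring $y$. Changing one neighbor changes the update distribution of a vertex by at most $1/s$ in total variation. Subtracting the equations for $h$ at two configurations attaining $\osc_yh$ gives Dobrushin's estimate
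\[
\osc_yh\le\osc_yF+\frac1s\sum_{z\in U,\ z\sim y}\osc_zh.
\]
So the maximum and the sum of the numbers $\osc_yh$ are at most twice those for $F$.

Take first $F=\varphi$. Coloring an uncolored vertex outside $U$ replaces $\mathcal L$ by a generator $\mathcal L'$ that differs at no more than $\vartheta s$ vertices. The change in $\E\varphi$ is the expectation of $(\mathcal L'-\mathcal L)h$ under the new distribution. Therefore
\begin{equation}\label{eq:oneclass}
\text{this change is at most }4\vartheta\nmax\varphi\text{ in absolute value.}
\end{equation}
Next take $F=q^{-1}\sum_c\pm f_{w,c}$, with the signs of the covariances in \eqref{eq:thin}. Then $\sum_y\osc_yF\le2\vartheta s/q\le1$. If $\tau'$ is obtained from $\tau\sim\mu_U^\sigma$ by resampling $y$, then $\E|\varphi(\tau)-\varphi(\tau')|\le2(q/s)\theta\le6\theta$. By reversibility,
\[
\Cov(F,\varphi)=\frac12\sum_y\E\bigl[(h(\tau)-h(\tau'))(\varphi(\tau)-\varphi(\tau'))\bigr]\le6\theta.
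\]
Hence $\omega_1(\theta)\le6\theta$.

\emph{Several classes.} For $X\subseteq U$, let $P_X\varphi(\tau)$ be the expectation of $\varphi(\tau_X,\cdot)$ under $\mu_{U\setminus X}^{\sigma\cup\tau_X}$. This is defined for all $\tau_X\in Q^X$, and under $\mu_U^\sigma$ it is the conditional expectation given $\tau_X$. For $y\in X$ with $\tau_y=\star$,
\begin{equation}\label{eq:PX}
P_X\varphi(\tau^{y\gets b})-P_X\varphi(\tau)
=\frac{\E\bigl[f_{y,b}\,(\varphi^{y\gets b}-\varphi)\bigr]+\Cov(f_{y,b},\varphi)}{\E f_{y,b}}.
\end{equation}
Here expectations are under $\mu_{U\setminus X}^{\sigma\cup\tau_X}$, and $\varphi^{y\gets b}$ is $\varphi$ evaluated with color $b$ at $y$. Fact~\ref{fact:basic} gives $\nmax{P_X\varphi}\le L\nmax\varphi$.

Suppose $U$ meets $k\ge2$ classes, and let $X,X'$ be its intersections with two of them. If $\psi$ depends only on $X$, then $P_{X'}\psi=P_{X'}P_{U\setminus X}\psi$. By \eqref{eq:oneclass},
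\[
\nmax{P_{X'}\psi}\le4\vartheta L\nmax\psi=\tfrac12\nmax\psi.
\]
The same holds with $X$ and $X'$ exchanged.

Let $\varphi_0=\varphi$, and obtain $\varphi_1,\varphi_2,\ldots$ by applying $P_X$ and $P_{X'}$ alternately. Then $\nmax{\varphi_i}\le L$ for all $i$, and $\nmax{\varphi_i}\le2^{1-i}L$ for $i\ge1$. By \eqref{eq:PX}, we have $\navg{\varphi_i}\le\theta_i$, where
\[
\theta_0=\theta,\qquad\theta_{i+1}=8\theta_i+8L\,\omega_{k-1}(\theta_i).
\]
The covariance of $f_{w,c}$ with $\varphi_i-\varphi_{i+1}$ is the expected conditional covariance of $f_{w,c}$ and $\varphi_i$, given one class. Under this conditioning, $f_{w,c}$ becomes either zero or the same indicator for the remaining free vertices. Thus for every $r\ge1$,
\[
\omega_k(\theta)\le L\sum_{i<r}\omega_{k-1}(\theta_i)+2CL\,2^{1-r}.
\]
By induction each $\theta_i$ tends to zero with $\theta$. Let $\theta\to0$ and then $r\to\infty$.
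\end{proof}

\subsection{Changing the boundary condition}
Changing a boundary color allows colorings that were forbidden before. We express the resulting ratio of counts as an expectation under the \emph{old} distribution.

Let $\sigma,\sigma'\in Q^{V\setminus U}$ differ on a set $A$, and let $w\notin U\cup A$ have $\sigma_w=\star$. Call $(y,b)\in U\times[q]$ \emph{freed} if $\sigma$ gives color $b$ to some neighbor of $y$ and $\sigma'$ gives it to none.

\begin{lemma}\label{lem:local}
There is $g:Q^{U\cup\{w\}}\to[0,\e^{2|A|}]$ with the following properties.
\begin{enumerate}
\item For every $c\in Q$, the expectation of $g(\cdot,c)$ under $\mu_U^{\sigma^{w\gets c}}$ is $N_U(\sigma'^{\,w\gets c})/N_U(\sigma^{w\gets c})$.
\item For all $\tau$, $z\in U\cup\{w\}$ and $b\in[q]$,
\[
|g(\tau^{z\gets b})-g(\tau^{z\gets\star})|\le\e^{2|A|}\bigl(n_1+n_2/s+n_3/s^2\bigr).
\]
Here $n_1$ counts the neighbors $u\in A$ of $z$ with $\sigma'_u=b$, $n_2$ counts the freed pairs $(y,b)$ with $y\sim z$, and $n_3$ counts the freed pairs of any color with $y\sim z$.
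\end{enumerate}
\end{lemma}

\begin{proof}
Fix an order on $U$. Let $I$ range over the sets of freed pairs with distinct vertices, and let $\tau^I$ be $\tau$ overwritten by $I$. Set $\chi_I(\tau)=1$ if both of the following hold, and $\chi_I(\tau)=0$ otherwise:
\begin{itemize}
\item in $\tau^I$, no vertex of $I$ shares its color with a neighbor in $U\cup\{w\}$;
\item no vertex $y\in U$ outside $I$ has a neighbor $u\in A$ with $\sigma'_u=\tau_y\in[q]$.
\end{itemize}
For a vertex $y$ of $I$, let $L_{I,y}(\tau)\ge s$ count the colors not used by $\sigma$ or $\tau$ on the neighbors of $y$, ignoring the vertices of $I$ that come after $y$. Define
\[
g(\tau)=\sum_I\chi_I(\tau)\prod_{y\text{ in }I}\frac1{L_{I,y}(\tau)}.
\]
There are at most $\Delta|A|$ freed pairs, so $g\le(1+1/s)^{\Delta|A|}\le\e^{2|A|}$.

For (1), take a coloring $\tau'$ counted by $N_U(\sigma'^{\,w\gets c})$, and let $I$ be the set of freed pairs that it uses. These are its only conflicts with $\sigma^{w\gets c}$. Erase the colors on $I$ and recolor these vertices in order, each uniformly among the colors then available under $\sigma^{w\gets c}$. A coloring $\tau$ counted by $N_U(\sigma^{w\gets c})$ can result precisely when $\tau'=\tau^I$ and $\chi_I(\tau,c)=1$. Its probability is then $\prod_y1/L_{I,y}(\tau,c)$. Summing over $\tau$ and $\tau'$ proves (1).

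For (2), coloring $z$ with $b$ changes $\chi_I$ only if $n_1>0$ or $I$ contains a pair $(y,b)$ with $y\sim z$. The terms containing a given pair sum to at most $\e^{2|A|}/s$. Finally, $1/L_{I,y}$ changes only if $y\sim z$, and then by at most $1/s^2$.
\end{proof}

\section{Zero-freeness via Convex Enclosures}\label{sec:zero}

Give each vertex a weight vector $\lambda_v\in\mathbb C^Q$, and let
\[
Z(\lambda)=\sum_{\tau\in Q^V\text{ proper}}\ \prod_{v\in V}\lambda_v(\tau_v).
\]
Let $\mathbf e_b$ be the unit vectors of $\mathbb C^Q$, and put $\pi_t=(1-t)\mathbf e_\star+(t/q)\sum_{c\in[q]}\mathbf e_c$. A vertex $w$ is \emph{vacant} if $\lambda_w=\mathbf e_\star$. When $w$ is vacant and $Z(\lambda)\ne0$, its \emph{marginal vector} is
\[
R_w(c)=Z(\lambda^{w\gets\mathbf e_c})/Z(\lambda),\qquad c\in[q].
\]
For nonnegative weights, this is the probability that no neighbor of $w$ has color $c$.

Choose $\delta_1=\delta_1(\delta)\in(0,1)$ with $\ln(q/s)\le1-\delta_1$, and put $\eta=\delta_1/8$. Take a partition $V_1,\ldots,V_K$ from Lemma~\ref{lem:partition}, where $K$ is a large constant chosen in Section~\ref{sec:induction}. For $\mathbf t\in\mathbb C^K$, write $Z(\mathbf t)$ for the partition function with weight $\pi_{t_i}$ on $V_i$. Thus $Z(\mathbf0)=1$ and $Z(\mathbf1)=q^{-n}|\Omega(G,q)|$. The \emph{staircase} is the path from $\mathbf0$ to $\mathbf1$ formed by the points $(0,\ldots,0,t,1,\ldots,1)$ with $t\in[0,1]$.

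\begin{theorem}[Zero-freeness]\label{thm:zero}
There are $K$, $\Delta_0$ and $\rho\in(0,1)$, depending only on $\delta$ and $C$, such that for $\Delta\ge\Delta_0$ we have $Z(\mathbf t)\ne0$ at every $\mathbf t$ within $\ell_\infty$-distance $\rho$ of the staircase.
\end{theorem}

\subsection{Admissible weights and cascades}
Define
\[
D=\frac{(1+\eta)\Delta}K,\qquad d_i=\frac{1+\eta}{q-\min\{iD,\Delta\}},\qquad y_i=Dd_i.
\]
Then $D/q\le1/K$, $D/s\le2/K$, $d_i\le4/q$ and $y_i\le3/K$. For $K\ge16/\delta_1$, comparison with an integral gives
\begin{equation}\label{eq:Y}
\sum_{i=1}^Ky_i\le(1+\eta)\Bigl(\ln\frac qs+\frac{\eta\Delta+D}s\Bigr)\le1-\frac{\delta_1}4.
\end{equation}

Order $V$ so that $V_1$ comes first, then $V_2$, and so on. Let $W$ be an initial segment and let $\sigma\in Q^W$ be proper. A \emph{move} is a pair $(u,b)$ with $u\in W$ and $b\in Q\setminus\{\sigma_u\}$. It is \emph{dormant} if $b\in[q]$ is the color of an earlier neighbor of $u$. In that case the first such neighbor is its \emph{parent}. All other moves are \emph{seeds}.

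\begin{definition}[Admissible weights]
For $u\in W\cap V_i$, the vector $\lambda_u$ is \emph{$(a,m)$-admissible} for $\sigma$ if:
\begin{itemize}
\item $\lambda_u(\sigma_u)=1$;
\item $|\lambda_u(b)|\le d_i$ for every dormant move $(u,b)$;
\item $|\lambda_u(b)|\le a/q$ for every seed $(u,b)$ with $b\in[q]$;
\item the sum of $|\lambda_u(b)|$ over all seeds $(u,b)$ is at most $m$.
\end{itemize}
\end{definition}

A vacant vertex with an admissible weight has $\sigma_w=\star$. Extending $\sigma$ to later vertices does not affect admissibility.

For a set $\gamma$ of moves at distinct vertices, let $\sigma^\gamma$ be the result of performing them, and put $\zeta(\gamma)=\prod_{(u,b)\in\gamma}\lambda_u(b)$. We call $\gamma$ a \emph{cascade} if it contains exactly one seed and moves the parent of each of its dormant moves. A cascade is thus a tree rooted at its seed. If $\sigma^\gamma$ is proper, then all parents must move, so $\gamma$ splits uniquely into cascades.

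\begin{lemma}\label{lem:cascade}
Let $I\subseteq[K]$ and $x\ge1$. Suppose that numbers $T_i\le T$, for $i\in I$, satisfy
\[
T_i\ge x\exp\Bigl(\sum_{l\in I,\ l\ge i}y_lT_l\Bigr),\qquad y_iT\le\frac12.
\]
Suppose that the vertices of $W$ in these classes have $(a,m)$-admissible weights. Give each cascade contained in these classes the mass $|\zeta(\gamma)|x^{|\gamma|}$. Then the cascades that move a given vertex have total mass at most $2^{|I|}Tm$. Those containing a given move $(u,b)$ with $b\in[q]$ have total mass at most $T(a+2^{|I|+2}Tm)/q$.
\end{lemma}

\begin{proof}
Let $t_u$ be the total mass of the trees rooted at $u$, omitting the weight of the move at $u$. The children of $u$ are later neighbors taking the color $\sigma_u$. By reverse induction along the order, for $u\in V_i$,
\[
t_u\le x\prod_{l\in I,\ l\ge i}(1+d_lT_l)^D\le T_i.
\]
Let $M_i$ be the largest total mass through a vertex of $V_i$. A vertex $u$ either carries the seed, or deleting its subtree leaves a cascade through its parent. Hence
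\[
M_i\le Tm+Ty_i\sum_{l\in I,\ l\le i}M_l,
\qquad\text{so}\qquad
M_i\le2Tm+\sum_{l\in I,\ l<i}M_l.
\]
This gives $M_i\le2^{|I|}Tm$. A given seed has total mass at most $Ta/q$. A given dormant move determines its parent, and so has total mass at most $Td_i\max_lM_l$.
\end{proof}

Write $V_{\le j}=V_1\cup\cdots\cup V_j$, and similarly $V_{<j}$. We prove the following statement by downward induction on $j$.

\begin{definition}
Property $\mathsf H(j,\rho)$ is the following assertion. Suppose that $V_{\le j}$ has $(\rho,\rho)$-admissible weights for some proper $\sigma$, and each class $V_i$ with $i>j$ has weight $\pi_{t_i}$ with $|t_i-1|\le\rho$. Then $Z(\lambda)\ne0$, and $|R_w(c)|\le2$ for all vacant $w\in V_{\le j}$ and all $c\in[q]$.
\end{definition}

\begin{lemma}[Base case]\label{lem:base}
If $K$ is large in terms of $\delta$, then $\mathsf H(K,\rho_K)$ holds for some $\rho_K>0$ depending only on $\delta$ and $K$.
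\end{lemma}

The proof is a polymer expansion based on \eqref{eq:Y}, and is given in Appendix~\ref{app:base}.

\subsection{Polytopes and the splitting step}
Fix $j$, and suppose that $V_{<j}\subseteq W\subseteq V_{\le j}$. For $w\in W\cap V_j$, let $k\le D$ be the number of its neighbors in $V_j\setminus W$. Let $\mathcal P(\sigma,w)$ be the polytope of vectors $r_0\in\mathbb R^q$ with
\begin{align*}
r_0(b)&=0&&\text{if $\sigma$ gives color $b$ to a neighbor of $w$},\\
\tfrac18\bigl(1-48k/q\bigr)\le r_0(b)&\le1&&\text{otherwise}.
\end{align*}
We assume $K\ge96$, so the lower bound is at least $1/16$. For $0<m_0\le a_0$, let
\[
\mathcal E(a_0,m_0)=\Bigl\{\epsilon\in\mathbb C^q:\ \max_b|\epsilon(b)|\le a_0,\ \ \frac1q\sum_b|\epsilon(b)|\le m_0\Bigr\}.
\]
Our enclosure for $R_w$ is the convex set $\mathcal P(\sigma,w)+\mathcal E(a_0,m_0)$. Below, $\langle\lambda',r\rangle=\sum_{b\in Q}\lambda'(b)r(b)$.

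\begin{lemma}[Splitting]\label{lem:split}
There is an absolute constant $c_1\ge1$ such that the following holds when $a_0$ is small in terms of $\delta$. Let $v\in V_j$ be the first vertex after $W$, and let $t$ be within distance $m_0$ of $[0,1]$. Let $r\in\mathcal P(\sigma^{v\gets\star},v)+\mathcal E(a_0,m_0)$, and put $r(\star)=1$.

Then $S=\langle\pi_t,r\rangle\ne0$. Moreover, there are a probability vector $p$ on $Q$ and a decomposition $\pi_t=\sum_{c:\,p_c>0}\lambda^{(c)}$ such that:
\begin{enumerate}
\item $\langle\lambda^{(c)},r\rangle=p_cS$, and $p_c\le48/q$ for $c\in[q]$;
\item $\sigma^{v\gets c}$ is proper, and $\lambda^{(c)}$ is a nonzero multiple of a vector that is $(c_1a_0,c_1m_0)$-admissible for it.
\end{enumerate}
\end{lemma}

\begin{proof}
Write $r=r_0+\epsilon$, with $r_0(\star)=1$ and $\epsilon(\star)=0$. Choose $t_0\in[0,1]$ with $|t-t_0|\le m_0$. Let $\mathcal A$ consist of $\star$ and the colors that $\sigma$ gives to no neighbor of $v$. All neighbors of $v$ in $W$ precede $v$. So the colors outside $\mathcal A$ are exactly the dormant ones, and their number $N$ is at most $\min\{jD,\Delta\}$.

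Put $S_0=\langle\pi_{t_0},r_0\rangle$. Then $S_0\ge(1-t_0)+t_0s/(16q)\ge1/48$ and $|S-S_0|\le3m_0$. In particular $S\ne0$. For $c\in\mathcal A$, define $p_c$ and $h_c$ by
\[
p_c=\frac{\pi_{t_0}(c)r_0(c)}{S_0},\qquad(1+h_c)\,r(c)=r_0(c)\frac S{S_0},
\]
and put $p_c=0$ for other $c$. Since $r_0(c)\ge1/16$ on $\mathcal A$, we have $h_c=O(|\epsilon(c)|+m_0)$. Now set
\[
B=\sum_{c\in\mathcal A}\pi_{t_0}(c)\ge1-\frac Nq\ge\frac13,
\qquad
\nu=\frac1B\Bigl(\pi_t-\sum_{c\in\mathcal A}\pi_{t_0}(c)(1+h_c)\mathbf e_c\Bigr),
\]
\[
\lambda^{(c)}=\pi_{t_0}(c)\bigl((1+h_c)\mathbf e_c+\nu\bigr)\qquad(c\in\mathcal A).
\]
These vectors sum to $\pi_t$, and $\lambda^{(c)}=0$ if $p_c=0$. The choice of $h_c$ gives $\langle\nu,r\rangle=(S-S)/B=0$, which proves (1).

For a color $b\in\mathcal A$ we have $\nu(b)=O((|\epsilon(b)|+m_0)/q)$, and $\nu(\star)=O(m_0)$. For a dormant color we have $|\nu(b)|\le(1+m_0)/(q-N)$. The entry of $(1+h_c)\mathbf e_c+\nu$ at $c$ is $1+O(a_0)$. Dividing by this entry proves (2), provided that $a_0$ is small compared with $\eta$.
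\end{proof}

\subsection{The first-order estimate}
We next consider instances in which all of $V_j$ has been split.

\begin{lemma}\label{lem:first}
There is an absolute constant $c_2\ge1$ such that the following holds for $K\ge100$. Let $\sigma$ be proper on $W=V_{\le j}$, and let $w\in V_j$ be vacant. Give $U=V\setminus W$ the weight $\pi_1$. Give $V_{<j}$ weights that are $(0,0)$-admissible, and $V_j$ weights that are $(\Lambda m,m)$-admissible, where $1\le\Lambda\le K$.

Let $F_c(z)$ be the value of $R_w(c)$ after all seed weights are multiplied by $z$. Then $F(0)\in\mathcal P(\sigma,w)$, and
\[
\max_c|F_c'(0)|\le c_2(1+C)m,\qquad
\frac1q\sum_c|F_c'(0)|\le c_2m\bigl(\Lambda/K+\omega(\Lambda/K)\bigr).
\]
\end{lemma}

\begin{proof}
Expectations are under $\mu_U^\sigma$. Let $J_c(\sigma)$ indicate that $\sigma$ gives color $c$ to no neighbor of $w$. Every nonempty set of moves with a proper result contains a seed. Hence $F_c(0)=J_c(\sigma)\E f_{w,c}$, and $F(0)\in\mathcal P(\sigma,w)$ by Fact~\ref{fact:basic}.

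The terms linear in $z$ come from single cascades $\gamma$ with $\sigma^\gamma$ proper. Such a cascade has its seed in $V_j$ and so lies in $V_j$. Let $g_\gamma$ be the function from Lemma~\ref{lem:local} for $\sigma'=\sigma^\gamma$, and put $\varphi=\sum_\gamma\zeta(\gamma)g_\gamma$. The quotient rule and Lemma~\ref{lem:local}(1) give
\begin{align}
F_c'(0)={}&\sum_\gamma\zeta(\gamma)\bigl(J_c(\sigma^\gamma)-J_c(\sigma)\bigr)\,\E\bigl[f_{w,c}\,g_\gamma(\cdot,c)\bigr]\notag\\
&+J_c(\sigma)\,\E\bigl[f_{w,c}\,(\varphi(\cdot,c)-\varphi(\cdot,\star))\bigr]
+J_c(\sigma)\Cov\bigl(f_{w,c},\varphi(\cdot,\star)\bigr).\label{eq:derivative}
\end{align}

Apply Lemma~\ref{lem:cascade} with $I=\{j\}$, $x=\e^2$ and $T_j=T=2\e^2$. Its hypotheses hold because $y_j\le3/100$. The mass through a vertex is at most some $M_{\mathrm v}=O(m)$, and the mass through a move to a given color is at most some $M_{\mathrm c}=O(\Lambda m/q)$. Let $B_y$ be the set of colors that $\sigma$ gives to the neighbors of $y$ in $V_j$, so that $|B_y|\le D$.

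Consider the first term of \eqref{eq:derivative}. If $J_c(\sigma)=1$, a contributing cascade moves a neighbor of $w$ to color $c$. If $J_c(\sigma)=0$, it moves every neighbor of $w$ of color $c$, and in particular $c\in B_w$. So this term is at most
\begin{equation}\label{eq:direct}
DM_{\mathrm c}+M_{\mathrm v}\mathbf 1[c\in B_w]
\end{equation}
in absolute value.

Similarly, a cascade that frees $(y,b)$ moves every neighbor of $y$ of color $b$. Such cascades have total mass at most $M_{\mathrm v}\mathbf1[b\in B_y]$. By Lemma~\ref{lem:local}(2), for every $u\in U\cup\{w\}$,
\begin{equation}\label{eq:indirect}
|\varphi(\tau^{u\gets b})-\varphi(\tau^{u\gets\star})|
\le DM_{\mathrm c}+\frac{M_{\mathrm v}}s\,\bigl|\{y\sim u:b\in B_y\}\bigr|+\frac{M_{\mathrm v}\Delta D}{s^2}.
\end{equation}
Both \eqref{eq:direct} and \eqref{eq:indirect} are $O(m)$, and their averages over the color are $O(\Lambda m/K)$. This bounds the first two terms of \eqref{eq:derivative}. It also shows that $\nmax\varphi=O(m)$ and $\navg\varphi=O(\Lambda m/K)$. For the last term, apply Fact~\ref{fact:basic} and Lemma~\ref{lem:thin} to the real and imaginary parts of $\varphi(\cdot,\star)$, divided by a suitable absolute multiple of $m$.
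\end{proof}

\subsection{Induction over the classes}\label{sec:induction}
Put $\Lambda=2c_1c_2(1+C)$. Fix $K\ge\max\{100,\Lambda,16/\delta_1\}$ so large that Lemma~\ref{lem:base} applies and
\begin{equation}\label{eq:K}
c_1c_2\bigl(\Lambda/K+\omega(\Lambda/K)\bigr)\le\tfrac12.
\end{equation}
Then fix $\Delta_0$ so that Lemmas~\ref{lem:partition} and~\ref{lem:thin} apply.

\begin{proposition}\label{prop:step}
Suppose that $\mathsf H(j,\rho)$ holds, with $j\ge1$ and $\rho\le1$. There is $\rho'\in(0,\rho)$, depending only on $\rho,\delta,C$, with the following property. Suppose that:
\begin{itemize}
\item $V_{<j}$ has $(\rho',\rho')$-admissible weights;
\item $V_j$ has weight $\pi_{t_j}$, with $t_j$ within distance $\rho'$ of $[0,1]$;
\item each $V_i$ with $i>j$ has weight $\pi_{t_i}$, with $|t_i-1|\le\rho'$.
\end{itemize}
Then $Z(\lambda)\ne0$, and $|R_w(c)|\le2$ for all vacant $w\in V_{<j}$. In particular, $\mathsf H(j-1,\rho')$ holds.
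\end{proposition}

\begin{proof}
Put $a_0=\Lambda m_0$, $m=c_1m_0$ and $a=c_1a_0$. Choose $m_0\in(0,1)$ so small that Lemma~\ref{lem:split} applies, $a\le\rho/2$ and $4(a/\rho)^2\le m_0/4$. Set $\rho'=m_0\rho/16$.

We allow more general instances. Let $W$ be an initial segment with $V_{<j}\subseteq W\subseteq V_{\le j}$, and let $\sigma$ be proper on $W$. Give $W\cap V_j$ weights that are $(a,m)$-admissible, and keep the other weights as in the statement. We prove the following by induction on $|V_j\setminus W|$:
\begin{enumerate}
\item[(i)] $Z(\lambda)\ne0$, and $|R_w(c)|\le2$ for all vacant $w\in W$;
\item[(ii)] $R_w\in\mathcal P(\sigma,w)+\mathcal E(a_0,m_0)$ for all vacant $w\in W\cap V_j$.
\end{enumerate}
The proposition is the case $W=V_{<j}$.

\emph{The case $W=V_{\le j}$.} Part (i) follows from $\mathsf H(j,\rho)$. For (ii), multiply the seed weights in $V_j$ by $z$. Multiply the seed weights in $V_{<j}$, and the differences $t_i-1$ for $i>j$, by $z'$. Let $F_c(z,z')$ be the resulting value of $R_w(c)$. By $\mathsf H(j,\rho)$, it is analytic and bounded by $2$ for $|z|\le\rho/a$ and $|z'|\le\rho/\rho'$. Cauchy's estimates give
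\[
|F_c(1,1)-F_c(1,0)|\le\frac{4\rho'}\rho=\frac{m_0}4,
\qquad
|F_c(1,0)-F_c(0,0)-\partial_zF_c(0,0)|\le4\Bigl(\frac a\rho\Bigr)^2\le\frac{m_0}4.
\]
By Lemma~\ref{lem:first}, the choice of $\Lambda$, and \eqref{eq:K}, we have $F(0,0)\in\mathcal P(\sigma,w)$ and $\partial_zF(0,0)\in\mathcal E(a_0/2,m_0/2)$. This proves (ii).

\emph{The inductive step.} Let $v\in V_j$ be the first vertex after $W$. Making $v$ vacant gives an instance covered by the induction hypothesis. Let $Z_\star\ne0$ be its partition function, and let $r$ be the marginal vector of $v$ in it, extended by $r(\star)=1$. Since $Z$ is linear in the weight of $v$,
\[
Z(\lambda^{v\gets\lambda'})=Z_\star\langle\lambda',r\rangle\qquad\text{for every }\lambda'\in\mathbb C^Q.
\]
By (ii), Lemma~\ref{lem:split} applies to $r$. It gives $Z(\lambda)=Z_\star S\ne0$ and $Z(\lambda^{v\gets\lambda^{(c)}})=p_cZ(\lambda)$.

For a vacant $w\in W$, let $R_w^{(c)}$ be its marginal vector when $v$ has weight $\lambda^{(c)}$. The numerator of $R_w$ is also linear in the weight of $v$, so
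\[
R_w=\sum_{c:\,p_c>0}p_c\,R_w^{(c)}.
\]
Rescaling the weight of $v$ does not change $R_w^{(c)}$, so the induction hypothesis applies to each term. Part (i) follows by convexity.

For (ii), the error terms average to a point of $\mathcal E(a_0,m_0)$. If $v\not\sim w$, all the polytopes coincide. If $v\sim w$, consider a color $b$ that $\sigma$ gives to no neighbor of $w$. In every branch $c\ne b$, the lower bound for $b$ holds with $k-1$ in place of $k$. The branch $c=b$ has weight at most $48/q$. The averaged coordinate is therefore at least
\[
\tfrac18\bigl(1-48/q\bigr)\bigl(1-48(k-1)/q\bigr)\ge\tfrac18\bigl(1-48k/q\bigr).
\]
The remaining constraints hold in every branch.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:zero}]
Start from Lemma~\ref{lem:base}, with $\rho_K\le1$, and apply Proposition~\ref{prop:step} for $j=K,\ldots,1$. This gives radii $\rho_K>\cdots>\rho_0$, and we take $\rho=\rho_0/2$. If $|t_i|\le\rho$, then $\pi_{t_i}/(1-t_i)$ is $(\rho_0,\rho_0)$-admissible for the assignment $\sigma\equiv\star$. So the $j$th application covers all points within distance $\rho$ of the segment of the staircase on which $t_j$ varies.
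\end{proof}

\section{Approximate Counting of Colorings}\label{sec:fptas}
We follow the plan of \cite{YZ26}, which is to evaluate at high temperature and then extrapolate.

\begin{proof}[Proof of Theorem~\ref{thm:general}]
If $q\ge n^2/\eps$, output $q^n$. So we may assume that $q$ is polynomially bounded. If $q\ge100\Delta$, use Theorem~\ref{thm:yz} directly. If $q<100\Delta$ and $\Delta<\Delta_0$, use Theorem~\ref{thm:cfgzz}. In the remaining case, compute the partition by Lemma~\ref{lem:partition}. Let $\mathcal N$ be the open $\rho$-neighborhood of the staircase, on which $Z$ has no zeros by Theorem~\ref{thm:zero}.

We first fix a polynomial path that depends only on $K$ and $\rho$. A Bernstein approximation of the staircase is a rational polynomial map $P$ with $P(0)=\mathbf0$, $P(1)=\mathbf1$ and $P([0,1])\subseteq[0,1]^K\cap\mathcal N$. It sends some complex neighborhood of $[0,1]$ into $\mathcal N$. By \cite[Lemma~2.2.3]{Bar16}, a polynomial $\phi$ with nonnegative coefficients, $\phi(0)=0$ and $\phi(1)=1$ sends a disk $|u|\le\beta$, with $\beta>1$, into that neighborhood. After a small perturbation, its coefficients are rational. Put $\Phi=P\circ\phi$. Choose $\beta'\in(1,\beta)$ and a rational $u_0\in(0,1)$ such that
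\[
\beta'-u_0>1,\qquad\Phi([0,u_0])\subseteq[0,1/100]^K.
\]

The function $f(u)=\ln Z(\Phi(u))$, with $f(0)=0$, is analytic for $|u|\le\beta$. On $\mathcal N$ we have $|Z|\le3^n$. The Borel--Carath\'eodory inequality then gives $|f|=O(n)$ on the circle $|u|=\beta'$.

Let $p$ be the polynomial of degree at most $k$ that interpolates $f$ at the nodes $x_i=iu_0/k$, for $0\le i\le k$. By Hermite's formula,
\[
|f(1)-p(1)|=\biggl|\frac1{2\pi\mathrm i}\oint_{|u|=\beta'}\frac{f(u)}{u-1}\prod_{i=0}^k\frac{1-x_i}{u-x_i}\,\mathrm du\biggr|
=O\bigl(n(\beta'-u_0)^{-k}\bigr).
\]
This is at most $\eps/8$ for some $k=O(\ln(2n/\eps))$. The value $p(1)$ is a rational linear combination of the values $f(x_i)$, and the absolute values of the coefficients sum to at most
\[
\sum_{i=0}^k\frac{(k/u_0)^k}{i!\,(k-i)!}\le\Bigl(\frac{2\e}{u_0}\Bigr)^k=(n/\eps)^{O(1)}.
\]
It therefore suffices to find each $f(x_i)$ within an inverse-polynomial additive error.

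The number $Z(\Phi(x_i))$ is the probability that independent spins from $Q$ form a proper assignment, where each color has probability at most $1/(100q)$ at each vertex. Theorem~\ref{thm:yz} applies and gives the required accuracy in polynomial time. We thus obtain $\widehat f$ with $|\widehat f-f(1)|\le\eps/4$. Since $|\Omega(G,q)|=q^n\e^{f(1)}$, we output $q^n\e^{\widehat f}$, computed to relative error $\eps/4$. All implicit constants depend only on $\delta$ and $C$.
\end{proof}

\section{Coupling Independence for Proper Colorings}\label{sec:ci}
The arguments in this section are known in substance. We include them because we need constants that do not depend on $\Delta$.

\subsection{General graphs}
Given an assignment of colors, possibly improper, and two distinct colors $a,b$, consider the graph on the vertices colored $a$ or $b$ that keeps only the edges joining the two colors. A \emph{flip} exchanges $a$ and $b$ on one component $S$ of this graph. In Vigoda's dynamics, each flip occurs at rate $p_{|S|}$, where
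\[
(p_1,\ldots,p_6)=\bigl(1,\tfrac{13}{42},\tfrac16,\tfrac2{21},\tfrac1{21},\tfrac1{84}\bigr),\qquad p_i=0\quad(i\ge7).
\]
Note that $ip_i\le1$ for all $i$. We quote his one-step estimate, summed over the colors and stated in continuous time.

\begin{theorem}[\cite{Vig00}]\label{thm:vigoda}
In any finite graph, let two assignments of colors from $[q]$ differ only at $v$. Their flips can be coupled so that the Hamming distance has drift at most $\frac{11}6\deg(v)-q$.
\end{theorem}

The passage from a contractive coupling to a bound on influences follows \cite{Liu21,BCCPSV22,CFGZZ25}.

\begin{lemma}\label{lem:civigoda}
If $q\ge(11/6+\delta)\Delta$, then $G$ is $(1/\delta)$-coupling independent.
\end{lemma}

\begin{proof}
Fix $U$ and $\sigma$. Delete the uncolored vertices outside $U$ and the edges with no end in $U$. Let $\mathcal L$ generate the dynamics on $[q]^U$ that performs only the flips whose component lies in $U$. The distribution $\mu_U^\sigma$ is reversible for it.

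To apply Theorem~\ref{thm:vigoda}, attach to each vertex $u\notin U$ seven leaves of every color other than $\sigma_u$. Every component containing $u$ now has rate zero. At such an assignment, the flips of the enlarged graph therefore act on $U$ exactly as $\mathcal L$ does. Degrees in $U$ have not changed, so adjacent assignments have a coupling with drift at most $-\delta\Delta$. By path coupling, $\e^{t\mathcal L}$ contracts Lipschitz constants for the Hamming distance by the factor $\e^{-\delta\Delta t}$. Hence, for a $1$-Lipschitz function $\varphi$, the equation $-\mathcal Lh=\varphi-\E_{\mu_U^\sigma}\varphi$ has a solution $h$ that is $1/(\delta\Delta)$-Lipschitz.

Now give color $c$ to an uncolored vertex $w\notin U$, and let $\mathcal L'$ be the new generator. This only disables flips. A disabled flip contains a neighbor $y$ of $w$ and uses the colors $\{\tau_y,c\}$, so there are at most $\Delta$ of them. Thus $|(\mathcal L'-\mathcal L)h|\le1/\delta$. The expectation of $(\mathcal L'-\mathcal L)h$ under the new distribution is the change in $\E\varphi$. Kantorovich duality gives the required coupling.
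\end{proof}

Theorem~\ref{thm:main} follows from Theorem~\ref{thm:general} and Lemma~\ref{lem:civigoda}, since $11/6>\e/(\e-1)$.

\subsection{Triangle-free graphs}
We use the recursive coupling of \cite{GMP05} and the marginal bound of \cite{GKM15}; see also \cite{CF24}.

\begin{proof}[Proof of Corollary~\ref{cor:trianglefree}]
Put $\alpha=\alpha^*+\delta$, and consider all triangle-free graphs of maximum degree at most $\Delta$. Let $y\in U$ have $d$ neighbors in $U$. The set $L$ of colors not used on its other neighbors has size at least $q-\Delta+d\ge\alpha d$. Each color has probability at most $1/\ell$ at $y$, where $\ell$ is the expected number of colors available at $y$ when $y$ is left uncolored.

Given all other vertices, the $d$ neighbors are independent, and each is uniform on at least $s$ colors. The inequality of arithmetic and geometric means gives $\ell\ge|L|(1-1/s)^{sd/|L|}$. Since $\e^{1/\alpha}<\alpha$, there is $\delta'=\delta'(\delta)>0$ such that $d/\ell\le1-\delta'$ for all large $\Delta$. Also $\ell\ge s$.

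Let $B_k$ be the largest optimal coupling cost, over instances with $|U|\le k$, of changing the value at a boundary vertex with only one neighbor $y$ in $U$. A boundary vertex with $d$ neighbors in $U$ can be split into $d$ such vertices, so changing it costs at most $dB_k$.

To bound $B_k$, couple the two colors of $y$ optimally. The two marginals arise from one distribution by forbidding at most one color each. They therefore disagree with probability at most the largest probability of a single color. If they agree, the rest can be coupled identically. Otherwise $y$ becomes a boundary vertex whose value has changed. Hence
\[
B_k\le\frac1s+(1-\delta')B_{k-1},\qquad B_0=0.
\]
It follows that $G$ is $C$-coupling independent with $C=\Delta/(s\delta')\le2/\delta'$. Apply Theorem~\ref{thm:general}.
\end{proof}

\appendix
\section{Proof of the Base Case}\label{app:base}

\begin{proof}[Proof of Lemma~\ref{lem:base}]
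Here $W=V$. Choose $x\in(1,\e]$ with $x^3(1-\delta_1/4)\le1$, and set
\[
Y_i=\sum_{l\ge i}y_l,\qquad T_i=\frac x{1-x^2Y_i},\qquad T=\frac{x^2}{x-1}.
\]
By \eqref{eq:Y}, we have $0<T_i\le T$, and $T_{K+1}=x$. Take $K$ so large that $y_iT\le\min\{1/2,\,1-1/x\}$ for all $i$. Then $T_i/T_{i+1}=1+xy_iT_i\le x$, and therefore
\[
\ln\frac{T_i}{T_{i+1}}=-\ln(1-xy_iT_{i+1})\ge xy_iT_{i+1}\ge y_iT_i.
\]
Summing these inequalities verifies the hypotheses of Lemma~\ref{lem:cascade} with $I=[K]$.

Write $x=\e^{2\kappa}$ and $\xi=\kappa/2$. For sufficiently small $\rho_K$, Lemma~\ref{lem:cascade} bounds the mass of the cascades through a vertex by $\xi$, and through a move to a given color by $\xi/q$.

\emph{Polymers.} A move $(u,b)$ with $b\in[q]$ \emph{displaces} every neighbor $u'$ of $u$ with $\sigma_{u'}=b$. If $\sigma^\gamma$ is proper, then $\gamma$ moves every vertex that it displaces. A \emph{polymer} is a nonempty set $\Gamma$ of moves that is connected under displacement and has $\sigma^\Gamma$ proper. Two polymers are compatible if they move disjoint sets of vertices and do not move two adjacent vertices to the same color in $[q]$. Then $Z(\lambda)$ is the polymer partition function with weights $\zeta(\Gamma)$.

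We claim that for every cascade $\gamma_0$,
\begin{equation}\label{eq:explore}
\sum_{\Gamma}|\zeta(\Gamma)|\e^{\kappa|\Gamma|}\le|\zeta(\gamma_0)|\e^{2\kappa|\gamma_0|},
\end{equation}
where the sum is over the polymers having $\gamma_0$ as one of their cascades. Reveal the cascades of $\Gamma$ with a queue that initially contains $\gamma_0$. Process a cascade $\gamma$ from the queue in two stages.
\begin{enumerate}
\item Reveal all unrevealed cascades that displace a vertex of $\gamma$.
\item While some vertex displaced by $\gamma$ lies in no revealed cascade, reveal the cascade through the first such vertex.
\end{enumerate}
Newly revealed cascades join the queue. Since $\Gamma$ is connected, all of it is revealed.

Weight an outcome of this processing by the product of the masses of the new cascades. The outcomes of the first stage have total weight at most $\exp(|\gamma|\Delta\xi/q)\le\e^{\kappa|\gamma|}$. In the second stage each choice has total mass at most $\xi\le1$, and the previous choices determine when to stop. Its outcomes therefore have total weight at most $1$.

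Now weight each cascade $\gamma'$ still to be revealed by $|\zeta(\gamma')|\e^{\kappa|\gamma'|}$. By induction on the number of remaining steps, all continuations from a given queue have total weight at most $\prod_{\gamma\text{ in the queue}}\e^{\kappa|\gamma|}$. Indeed, a new cascade contributes its weight times its factor in this product, which is exactly its mass. This proves \eqref{eq:explore}.

\emph{Conclusion.} By \eqref{eq:explore}, the sum of $|\zeta(\Gamma)|\e^{\kappa|\Gamma|}$ over the polymers through a vertex is at most $\xi$. Over the polymers containing a move to a given color, it is at most $\xi/q$. Hence
\[
\sum_{\Gamma'\not\sim\Gamma}|\zeta(\Gamma')|\e^{\kappa|\Gamma'|}\le|\Gamma|\bigl(\xi+\Delta\xi/q\bigr)\le\kappa|\Gamma|.
\]
Theorem~\ref{thm:kp} gives $Z(\lambda)\ne0$.

Finally, let $w$ be vacant. The numerator of $R_w(c)$ sums over the compatible families that move every neighbor of $w$ of color $c$, and move no neighbor of $w$ to color $c$. Repeatedly choose the polymer through the first uncovered neighbor of color $c$, obtaining $\Gamma_1,\ldots,\Gamma_k$. The sum over the rest of the family is a partition function with two kinds of polymers deleted: those incompatible with some $\Gamma_i$, and those moving a neighbor of $w$ to $c$. By Theorem~\ref{thm:kp}, its modulus is at most
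\[
|Z(\lambda)|\exp\Bigl(\xi+\kappa\sum_i|\Gamma_i|\Bigr).
\]
Each successive choice has total weight $\sum|\zeta(\Gamma_i)|\e^{\kappa|\Gamma_i|}\le\xi\le1$. Therefore $|R_w(c)|\le\e^\xi\le2$.
\end{proof}

\end{document}
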